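# A null condition theorem for wave systems with arbitrary light cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider quadratic quasilinear wave systems in three space dimensions in which each equation has its own constant Lorentzian metric. The light cones may cross, touch or coincide. We formulate a null condition and prove global existence, $t^{-1}$ decay and scattering for small compactly supported data. Without the null condition we prove that the lifespan exceeds every power of $1/\varepsilon$. The only symmetries used are translations and scaling.

## 1. Introduction

Write $X=(t,x)\in\mathbb R^{1+3}$, with dual variable $Z=(\tau,\xi)$. For $a$ in a finite index set, let
$$g_a(Z)=\tau^2+2\tau\,p_a\cdot\xi-\xi\cdot A_a\xi,\qquad \Box_a=g_a(\partial),$$
where $p_a\in\mathbb R^3$ and $A_a$ is positive definite. We identify $g_a$ with its matrix and put $g_a(Z,Z')=Z\cdot g_aZ'$. The characteristic cone is $\Sigma_a=\{g_a(Z)=0\}$, and the light cone is $C_a=g_a\Sigma_a$.

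We study
$$\Box_a\phi^a=F^a:=\sum_bG_{ab}^{\mu\nu}(\partial\phi)\,\partial_\mu\partial_\nu\phi^b+Q_a(\partial\phi).\tag{1}$$
Here $G,Q$ are real and smooth, $G(0)=0$, $Q(v)=O(|v|^2)$, and $G_{ab}^{\mu\nu}=G_{ba}^{\mu\nu}=G_{ab}^{\nu\mu}$.

### Previous results

For a single metric, Christodoulou [C] and Klainerman [K] proved small data global existence under the null condition. Without it, solutions can blow up [J], but exist almost globally [JK]. For several *isotropic* speeds, the null condition theorem is due to Yokoyama [Y] and Sideris–Tu [ST]. These proofs use rotational symmetry, which (1) lacks.

The anisotropic problem goes back to John and to a program of Klainerman from the 1980s; see [W, §1.1]. The best results I know are the following.

* Liess [L] treated crystal optics with higher order nonlinearities.
* Anderson [A] treated a cubic system in two space dimensions with transversal cones.
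* Wang [W] treated a quadratic *semilinear* system of two equations in three dimensions. Its cones are nested and touch along one axis. It has no self-interactions, and its mixed terms have a null structure along that axis.
* Klainerman and Wang [KW] treated arbitrary diagonal $A_a$ with *cubic semilinear* nonlinearities.

None of these covers quadratic nonlinearities with crossing cones, or anisotropic quadratic quasilinear systems.

### New results

Write the quadratic part of $F^a$ as
$$\sum_{b,c}\big(q_{abc}^{\mu\nu}\partial_\mu\phi^b\partial_\nu\phi^c+k_{abc}^{\mu\nu\sigma}\partial_\mu\partial_\nu\phi^b\partial_\sigma\phi^c\big),\qquad q_{abc}^{\mu\nu}=q_{acb}^{\nu\mu}.$$
Its symmetrized symbol is
$$m_{abc}(Z_1,Z_2)=-q_{abc}(Z_1,Z_2)-\tfrac i2\big[k_{abc}(Z_1,Z_1,Z_2)+k_{acb}(Z_2,Z_2,Z_1)\big].$$

**Definition.** The system satisfies the *null condition* if the following hold for all $a,b,c$.

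**(N1)** If $0\ne\zeta\in\Sigma_a\cap\Sigma_b\cap\Sigma_c$ and $\Sigma_b,\Sigma_c$ are tangent at $\zeta$ (that is, $g_b\zeta\parallel g_c\zeta$), then $q_{abc}(\zeta,\zeta)=k_{abc}(\zeta,\zeta,\zeta)=0$.

**(N2)** If $Z\in\Sigma_a\setminus\Sigma_b$ and $C_b\cap Z^\perp=C_c\cap Z^\perp$, then $m_{abc}(Z_1,Z_2)=0$ for all nonzero $Z_1\in\Sigma_b$, $Z_2\in\Sigma_c$ with $Z_1+Z_2=Z$ and $g_bZ_1\parallel g_cZ_2$.

Throughout, the data $(\phi,\partial_t\phi)|_{t=0}$ are smooth, are supported in $|x|\le1$, and have $H^{N+1}\times H^N$ norm at most $\varepsilon$.

**Theorem A.** *Assume the null condition. There are $N$ and $\varepsilon_0,\beta,C>0$ such that, for $\varepsilon\le\varepsilon_0$, system (1) has a unique smooth solution for all $t\ge0$, and*
$$|\partial\phi(t,x)|\le C\varepsilon\langle t\rangle^{-1}.$$
*Moreover, there are solutions of $\Box_a\phi^a_+=0$ with $\|\partial(\phi-\phi_+)(t)\|_{L^2}\le C\varepsilon\langle t\rangle^{-\beta/2}$.*

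**Theorem B.** *Assume no null condition. For every $M\geq1$ there are $N$ and $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$, the solution exists and satisfies $|\partial\phi|\lesssim\varepsilon\langle t\rangle^{-1}$ for $0\le t\le\varepsilon^{-M}$.*

**Condition (N2) is almost always empty.** If $Z,Z_1,Z_2$ as in (N2) exist, then $g_bZ_1\in Z^\perp$, so the common section is a nondegenerate cone. Hence $g_c^{-1}-sg_b^{-1}$ vanishes on $Z^\perp$ for some $s\neq0$. This gives $Z\notin\Sigma_c$ and $\operatorname{rank}(g_b-sg_c)\le2$. Also $g_b\ne g_c$, since otherwise $Z_1\parallel Z_2$ and $Z\in\Sigma_b$. Thus (N2) concerns only three distinct metrics in special position.

For isotropic speeds, the null condition is therefore exactly the classical one. For two metrics with $p_1=p_2=0$ and $\det(A_1-A_2)\ne0$, the cones are nowhere tangent, so *the null condition places no restriction on the mixed terms*. For example, Theorem A applies to
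$$(\partial_t^2-\Delta)\phi^1=\partial_t\phi^1\partial_t\phi^2,\qquad(\partial_t^2-4\partial_1^2-\tfrac14\partial_2^2-2\partial_3^2)\phi^2=\partial_t\phi^1\partial_t\phi^2 .$$
It also applies to every cubic system (1).

**Limitations.** By [J], (N1) cannot be omitted. I do not know whether (N2) is needed for global existence, and I do not obtain the lifespan $e^{c/\varepsilon}$ in Theorem B. For their systems, [W] and [KW] allow noncompactly supported data.

### The idea

Klainerman and Wang [KW] observed that regularity under $S=X\cdot\partial_X$ is radial regularity of the Fourier transform. Combined with an area bound for spherical zones, this turns a Fourier sup norm bound into $t^{-1}$ decay.

We also apply these two facts to the *nonlinearity*. Radial regularity lets us replace the spacetime Fourier transform of a product by its average along a ray. That average is bounded by the $L^2$ norms of the projections of the two factors along the ray. The zone bound shows that the projection of a characteristic cone is in $L^2$ up to logarithms. This gives Theorem B, and the null condition gains a further power of time.

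The proof also draws on spacetime bilinear estimates [KM], Fourier–Lebesgue norms [G], and space-time resonances [GMS, PS].

We use the standard local theory of symmetric hyperbolic systems and the Moser and interpolation inequalities [M, Ch. 2]. We also use the Łojasiewicz inequality [BCR, §2.6]: *if $f_1,f_2$ are continuous semialgebraic functions on a compact semialgebraic set, and $f_2=0$ implies $f_1=0$, then $|f_1|\le C|f_2|^{c}$ for some $C,c>0$.*

**Notation.** Put $\mathbf e=(1,0,0,0)$, $\hat f(Z)=\int e^{-iX\cdot Z}f\,dX$ and $\mathcal E=Z\cdot\partial_Z$. Then $\widehat{Sf}=-(\mathcal E+4)\hat f$. With $Z^\lambda=Z-i\lambda\mathbf e$, the transform of $e^{-\lambda t}f$ is $\hat f(Z^\lambda)$. The letter $\Gamma$ denotes any of $S,\partial_t,\partial_{x_i}$. Any one $g_a$ can be reduced to $\tau^2-|\xi|^2$ by a linear change of variables preserving $t$ and $S$.

## 2. Slabs and projections

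Let $g$ be one of the $g_a$. Put $\mathcal S=\{\frac12\le|Z|\le2\}$ and $\ell(\lambda)=\log(2+1/\lambda)$. The first bound below is the measure estimate of [KW].

**Lemma 1.** *For $Y\ne0$, $h,\lambda>0$ and $\frac12\le|s|\le2$,*
$$\big|\{\omega\in\mathbb S^2:|Y\cdot(s,\omega)|\le h\}\big|\lesssim\frac h{|Y|},\qquad\int_{\mathcal S\cap\{|Y\cdot Z|\le h\}}\frac{dZ}{|g(Z)|+\lambda}\lesssim\frac{h\,\ell(\lambda)}{|Y|}.$$

*Proof.* Normalize $Y=(Y_0,Y')$ to have length one. If $|Y'|\le|Y_0|/4$, the first set is empty unless $h\gtrsim1$. Otherwise it is a spherical zone of area at most $4\pi h/|Y'|\lesssim h$.

For the second bound, take $g=\tau^2-|\xi|^2$ and $|Z|\approx1$. Outside the region $\frac12\le|\tau|/|\xi|\le2$ we have $|g|\gtrsim1$, and the slab has volume $O(h)$. Inside it, write $Z=r(s,\omega)$, so that $|g|\approx||s|-1|$. Apply the first bound and integrate in $r$ and $s$. ∎

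For a unit vector $\zeta$, let $\pi$ be the orthogonal projection onto $\zeta^\perp$. Define
$$\Pi\nu(w)=\int_{\mathbb R}|\nu(w+s\zeta)|\,ds,\qquad[\nu]_\zeta=\|\Pi\nu\|_{L^2(\zeta^\perp)},\qquad\|f\|_\zeta=[\hat f]_\zeta.$$
For every $Y$, Fubini's theorem gives
$$\int_{\mathbb R}(|\nu|*|\nu'|)(s\zeta+Y)\,ds=\int_{\zeta^\perp}\Pi\nu(w)\,\Pi\nu'(\pi Y-w)\,dw\le[\nu]_\zeta[\nu']_\zeta.\tag{2}$$
By Cauchy–Schwarz, Minkowski and Plancherel,
$$\|f\|_\zeta\lesssim\|f\|_{H^1(\mathbb R^4)},\qquad\|\eta(t)f\|_\zeta\lesssim\|\hat\eta\|_{L^1}\|f\|_\zeta,\qquad\sup_t\|f(t)\|_{L^2}\lesssim\|f\|_{\mathbf e}.\tag{3}$$

**Lemma 2.** *Uniformly in $\zeta$ and $\lambda>0$, we have $\big[\mathbf 1_{\mathcal S}/(|g|+\lambda)\big]_\zeta\lesssim\ell(\lambda)^2$.*

*Proof.* We may assume $\lambda<1$. Split $\mathcal S$ into the $O(\ell)$ pieces $h<|g(Z,\zeta)|\le2h$, where $h=2^j\lambda$ and $j\ge0$, and the piece $|g(Z,\zeta)|\le\lambda$, for which we set $h=\lambda$. Let $\nu$ be the restriction of our function to one piece.

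Lemma 1 with $Y=g\zeta$ gives $\|\Pi\nu\|_{L^1}\lesssim h\ell$. Also $\|\Pi\nu\|_{L^\infty}\lesssim\ell/h$. This is trivial on the last piece. On the others, use $g(w+s\zeta)$ as the integration variable: it is a polynomial in $s$ of degree at most two, with derivative $2g(Z,\zeta)$. Hence each piece has $[\nu]_\zeta\lesssim\ell$. ∎

## 3. The resonant set

This is the only place where the null condition is used.

**Lemma 3.** *Let $0<\lambda\le h\le1$, $R\ge2+\log(1/\lambda)$, $R^{-1}\le|Z|\le R$ and $Y\in\mathbb R^4$. Put*
$$\nu_b(W)=\frac{\mathbf 1_{R^{-1}\le|W|\le R}}{|g_b(W)|+\lambda},\qquad d\mathcal M=\nu_b(Z_1)\nu_c(Z_2)\,dZ_2\,d\rho,$$
*where $\frac12\le\rho\le2$ and $Z_1=\rho Z+Y-Z_2$. Then $\mathcal M$ has mass at most $R^{C_1}$.*

*If the null condition holds, $|Y|\le h$ and $|g_a(Z)|\le h$, then*
$$\int_{\mathcal D}|m_{abc}(Z_1,Z_2)|\,d\mathcal M\le R^{C_1}h^{c_1},\qquad\mathcal D=\{|g_b(Z_1)|,\,|g_c(Z_2)|,\,|g_c(Z_2,Z)|\le h\}.$$
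*The constants $C_1,c_1>0$ depend only on the system.*

*Proof.* Write $x\lessapprox y$, or $x=O_R(y)$, if $|x|\le R^Cy$ with $C$ depending only on the system. Let $\zeta=Z/|Z|$. Applying Lemmas 1 and 2 on dyadic shells gives
$$[\nu_b]_\zeta,\ [\nu_c]_\zeta\lessapprox1,\qquad\int_{|g_c(Z_2,Z)|\le h}\nu_c\,dZ_2\lessapprox h.\tag{4}$$
The mass bound follows from (2).

Since $m_{abc}=O_R(1)$, we may assume $h\le R^{-C_0}$ with $C_0$ as large as we like. It suffices to split $\mathcal D$ into regions on which either the mass or the symbol is $O_R$ of a positive power of $h$.

Where $|g_b(Z_1,Z)|\ge h^{1/2}$, use $\partial_\rho g_b(Z_1)=2g_b(Z_1,Z)$ to get $\int\nu_b(Z_1)\,d\rho\lessapprox h^{-1/2}$. By (4), this region has mass $O_R(h^{1/2})$. From now on we therefore assume
$$|g_b(Z_1,Z)|\le h^{1/2}.\tag{5}$$

**Two Łojasiewicz inequalities.** By (N1), there is $c_0>0$ such that all unit vectors $\zeta$ satisfy
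$$|q_{abc}(\zeta,\zeta)|+|k_{abc}(\zeta,\zeta,\zeta)|+|k_{acb}(\zeta,\zeta,\zeta)|\lesssim\big(|g_a(\zeta)|+|g_b(\zeta)|+|g_c(\zeta)|+|g_b\zeta\wedge g_c\zeta|\big)^{c_0}.\tag{6}$$

For the second inequality, introduce the quadratic form
$$\Delta_b^\Xi(W)=g_b(W,\Xi)^2-g_b(\Xi)g_b(W).$$
It depends only on $W$ modulo $\mathbb R\Xi$, and it is nonzero if $\Xi\neq0$. If $|\Xi|=1$, the Schur complement formula gives
$$\det\big(\Delta_b^\Xi|_{\Xi^\perp}\big)=-g_b(\Xi)^2\det g_b.\tag{7}$$
We claim that, after decreasing $c_0$, for $|W_1|,|W_2|\le1$ and $\Xi=W_1+W_2$,
$$\begin{aligned}|W_1||W_2||g_b(\Xi)||m_{abc}(W_1,W_2)|\lesssim\big(&|g_a(\Xi)|+|g_b(W_1)|+|g_c(W_2)|\\&+|g_b(W_1,\Xi)|+|g_c(W_2,\Xi)|+|\Delta_b^\Xi\wedge\Delta_c^\Xi|\big)^{c_0}.\end{aligned}\tag{8}$$
The wedge product is taken in the vector space of quadratic forms.

To prove this, suppose that the right side vanishes and that $W_1,W_2,g_b(\Xi)$ are nonzero. Then $\Delta_c^\Xi$ is a nonzero multiple of $\Delta_b^\Xi$, so $g_c(\Xi)\ne0$ by (7). Each class modulo $\mathbb R\Xi$ has a representative $W$ with $g_b(W,\Xi)=0$. For this representative, the matrix $\Delta_b^\Xi$ satisfies $\Delta_b^\Xi W=-g_b(\Xi)\,g_bW$. Hence
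$$C_b\cap\Xi^\perp=\{\Delta_b^\Xi W:\Delta_b^\Xi(W)=0\}.$$
The same holds for $c$, so the two sections agree. Also
$$g_bW_1\parallel\Delta_b^\Xi W_1\parallel\Delta_c^\Xi W_2\parallel g_cW_2.$$
Thus $m_{abc}(W_1,W_2)=0$ by (N2), and the Łojasiewicz inequality gives (8).

Set $\gamma=h^{\min(c_0/8,\,1/100)}$.

**Case 1: $|g_b(\zeta)|\le\gamma$.** Then $|g_b(\zeta,\mathbf e)|\gtrsim1$. Choose $s_1$ so that $W=Z_1-s_1\zeta$ satisfies $g_b(W,\mathbf e)=0$. The form $g_b$ is negative definite on such vectors, so (5) gives $|W|^2\lesssim|g_b(W)|\lessapprox\gamma$. Consequently
$$Z_j=s_j\zeta+O_R(\gamma^{1/2}),\qquad|s_j|\ge(2R)^{-1}\quad(j=1,2),\qquad g_c(\zeta)=O_R(\gamma^{1/2}).$$
If $|g_b\zeta\wedge g_c\zeta|\le\gamma^{1/4}$, the symbol is small by (6).

Otherwise, note that $g_b\zeta$ and $g_c\zeta$ lie within $O_R(\gamma^{1/2})$ of $\zeta^\perp$. Write $Z_2=s\zeta+w$, with orthonormal coordinates $w_1,w_2,w_3$ on $\zeta^\perp$. After relabelling them, the map
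$$(w_1,w_2)\mapsto(g_b(Z_1),g_c(Z_2))$$
has Jacobian of size $\gtrsim R^{-2}\gamma^{1/4}$ on our region. By Bézout's theorem, it is at most four-to-one there. So the integral in $w_1,w_2$ is $O_R(\gamma^{-1/4})$. Since $w_3=O_R(\gamma^{1/2})$, the mass is $O_R(\gamma^{1/4})$.

**Case 2: $|g_b(\zeta)|>\gamma$.** Write $\Delta_b=\Delta_b^\zeta$, $\Delta_c=\Delta_c^\zeta$ and $Z_1=s\zeta+w$ with $w\in\zeta^\perp$. Since $g_b(Z_1,\zeta)=sg_b(\zeta)+O(|w|)$ and $|Z_1|\ge R^{-1}$, (5) forces $\gamma\lessapprox|w|$. Thus $w$ lies in
$$\mathcal A=\{w\in\zeta^\perp:\ \gamma\lessapprox|w|\le R,\ \ |\Delta_b(w)|+|\Delta_c(w)|\lessapprox h\}.$$

By (7), the eigenvalues of $\Delta_b|_{\zeta^\perp}$ have size between $C^{-1}\gamma^2$ and $C$. If this form is definite, $\mathcal A$ is empty. Otherwise there are linear coordinates $y$ on $\zeta^\perp$ with
$$\Delta_b=y_3^2-y_1^2-y_2^2,\qquad\gamma|w|\lesssim|y|\lesssim|w|,\qquad dw\lesssim\gamma^{-1}dy.$$
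In these coordinates put $P_\pm(\alpha)=\Delta_c(\cos\alpha,\sin\alpha,\pm1)$ and $d=\sup|P_+|=\sup|P_-|$.

*Suppose $d\le h^{1/4}$.* A quadratic form vanishing on the standard cone is a multiple of $y_3^2-y_1^2-y_2^2$. By equivalence of norms, $\Delta_c$ is therefore within $O(d)$ of a multiple of $\Delta_b$. This also holds in the $w$ coordinates, because $|y|\lesssim|w|$. Now (8) with $W_j=Z_j/R$ gives
$$|m_{abc}(Z_1,Z_2)|\lessapprox\gamma^{-1}h^{c_0/4}\le h^{c_0/8}.$$

*Suppose $d>h^{1/4}$.* By (2) and (4), the mass is $\lessapprox\|\Pi\nu_b\|_{L^2(\mathcal A)}$. With $z=g_b(w+s\zeta,\zeta)$, we have $g_b(\zeta)g_b(w+s\zeta)=z^2-\Delta_b(w)$. Since $|g_b(\zeta)|\ge\lambda$,
$$\Pi\nu_b(w)\le\int\frac{dz}{|z^2-\Delta_b(w)|+\lambda^2}\lessapprox\big(|\Delta_b(w)|+\lambda^2\big)^{-1/2}.$$
Write $y=(r\cos\alpha,r\sin\alpha,y_3)$. On $\mathcal A$ we have $r-|y_3|=O_R(h^{1/2})$ and $\gamma^2\lessapprox|y_3|$. Hence $|P_\pm(\alpha)|\lessapprox\gamma^{-4}h^{1/2}$, where $\pm$ is the sign of $y_3$.

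Factoring the quartic polynomial in $e^{i\alpha}$ given by $e^{2i\alpha}P_\pm$ shows that $|\{|P_\pm|\le\sigma\}|\lesssim(\sigma/d)^{1/4}$. So $\alpha$ lies in a fixed set of measure $O_R(\gamma^{-1}h^{1/16})$. Finally, $\int r\,dr/(|y_3^2-r^2|+\lambda^2)\lessapprox1$ over $r\lesssim R$. Therefore
$$\|\Pi\nu_b\|^2_{L^2(\mathcal A)}\lessapprox\gamma^{-2}h^{1/16}\le h^{1/25}.\qquad∎$$

## 4. The bootstrap and the energy estimate

Let $\kappa=1/100$. We choose $\beta\in(0,10^{-3}]$ later, and put
$$\delta=\beta/100,\qquad n=\lceil30/\delta\rceil+2,\qquad N=2n+1,\qquad\varepsilon_1=\varepsilon^{3/4}.$$
Fix a smooth cutoff $0\le\psi\le1$, equal to one on $[-1,1]$ and supported in $[-2,2]$.

For $T_*\ge4$, let $\phi$ solve the *truncated system*
$$\Box_a\phi^a=\theta F^a,\qquad\theta(t)=\psi(t/T_*),$$
with the given data. This agrees with (1) for $t\le T_*$ and is linear for $t\ge2T_*$. Implicit constants may depend on the system and on $\beta$, but not on $\varepsilon$ or $T_*$.

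For dyadic $L\ge1$, let $\chi_L(t)=\psi(t/L)-\psi(2t/L)$. For $t\geq0$ put
$$F_L^a=\chi_L\,\Box_a\big((1-\psi(t))\phi^a\big),$$
and extend by zero to $t<0$. Thus $F_L^a=\chi_L\theta F^a$ for $L\ge4$. Let $\phi_L^a$ be the forward solution of $\Box_a\phi_L^a=F_L^a$. For dyadic $T$,
$$\phi=\sum_{L\le2T}\phi_L\quad\text{on }2\le t\le2T.\tag{9}$$

The bootstrap assumptions are
$$|\Gamma^{\le1}\partial\phi|\le\varepsilon_1\langle t\rangle^{-1}\quad\text{for }0\le t\le2T_*,\tag{B1}$$
$$|\widehat{F_L^a}(Z^\lambda)|\le\varepsilon_1L^{-\beta}|Z|^{-5/4}\quad\text{for all }a,\ L,\ \lambda\ge0\text{ and }|g_a(Z)|\le4L^{-\kappa}.\tag{B2}$$

**Proposition 4.** *Assume either that the null condition holds and $\beta$ is small enough in terms of the system, or that $T_*\le\varepsilon^{-1/(4\beta)}$. For small $\varepsilon$, (B1) and (B2) imply the same bounds with $C\varepsilon$ in place of $\varepsilon_1$.*

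We assume (B1) and (B2) until the end of §6. Local theory gives $\|\Gamma^{\le N+1}\phi(t)\|_{L^2}\lesssim\varepsilon$ for $t\le8$. By finite propagation speed, $\phi$ is supported in $|x|\lesssim\langle t\rangle$, so $F_L$ is supported in $|X|\lesssim L$.

**Lemma 5.** *For $t\le2T_*$, $\lambda\ge0$ and $k\le n$,*
$$\|\Gamma^{\le N}\partial\phi(t)\|_{L^2}\lesssim\varepsilon\langle t\rangle^\delta,\tag{10}$$
$$\|\Gamma^{\le N-1}F_L\|_{L^2(\mathbb R^4)}\lesssim\varepsilon L^{-1/2+\delta},\qquad\|\Gamma^{\le20}F_L\|_{L^\infty}\lesssim\varepsilon L^{-2+\delta},\tag{11}$$
$$\big|\mathcal E^k[\widehat{F_L}(Z^\lambda)]\big|\lesssim\varepsilon L^2\langle Z\rangle^{-n}.\tag{12}$$

*Proof.* For $t\ge1$ we have $\partial_t=t^{-1}(S-x\cdot\nabla)$. The coefficients have bounded $\Gamma$ derivatives on the support of $\phi$, so it suffices to use $S$ and $\nabla$.

Put $v=\partial\phi$ and $H^{\mu\nu}=\operatorname{diag}(g_a^{\mu\nu})-\theta G^{\mu\nu}(v)$. Then $v$ solves the symmetric hyperbolic system
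$$H^{00}\partial_tv_0+2H^{0i}\partial_iv_0+H^{ij}\partial_iv_j=\theta Q,\qquad-H^{ij}\partial_tv_j+H^{ij}\partial_jv_0=0.$$
Write it as $\partial_tv+M^i(\theta,v)\partial_iv=\tilde Q(\theta,v)$. Since $(S+1)\partial=\partial S$,
$$(\partial_t+M^i\partial_i)\nabla^\alpha S^kv=\nabla^\alpha(S+1)^k\tilde Q-[\nabla^\alpha(S+1)^k,M^i]\partial_iv.\tag{13}$$
Let $E(t)^2$ be the sum of the symmetrizer energies of $\nabla^\alpha S^kv$ over $|\alpha|+k\le N$.

On a slab $I\times\mathbb R^3$ with $I=[T/2,T]\subset[1,2T_*]$, use the coordinates $s=\log(t/T)$ and $y=Tx/t$. Then $S=\partial_s$, $\nabla_x=e^{-s}\nabla_y$ and $dX\approx T\,ds\,dy$. The slab becomes a fixed domain, and $\theta$ has bounded $s$ derivatives.

The Moser inequalities on this domain and (B1) bound the right side of (13) in $L^2(I\times\mathbb R^3)$ by $C\varepsilon_1T^{-1}\cdot T^{1/2}\sup_IE$. Also $|\partial H|\lesssim\varepsilon_1/T$. The energy inequality now gives
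$$\sup_IE\le E(T/2)+C\varepsilon_1\sup_IE.$$
Iterating proves (10) for small $\varepsilon$.

The Moser inequalities on the same slabs give the first bound in (11). Sobolev embedding there gives $|\Gamma^{\le N-4}F|\lesssim\varepsilon$. Interpolating with $|F|\lesssim\varepsilon_1^2T^{-2}$ gives the second bound. Finally, $\|\Gamma^{\le2n}(e^{-\lambda t}F_L)\|_{L^1}\lesssim\varepsilon L^2$ uniformly in $\lambda\ge0$, which gives (12). ∎

## 5. Consequences of the Fourier bound

In this section, suppose that (B2) holds with a constant $A\ge\varepsilon$ in place of $\varepsilon_1$. We omit the index $a$.

The region in (B2) is star-shaped. Interpolate between (B2) and (12) on the segment $\{\rho Z:\frac12\le\rho\le1\}$, giving (12) the weight $\delta/3\ge3/n$. This yields, in that region,
$$\big|\mathcal E^{\le3}[\widehat{F_L}(Z^\lambda)]\big|\lesssim AL^{-\beta+\delta}|Z|^{-5/4}\langle Z\rangle^{-10}.\tag{14}$$

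Fix a dyadic $T\ge2$ and set
$$\lambda=1/T,\qquad h=T^{-\kappa},\qquad D=e^{-\lambda t}\,\partial\,e^{\lambda t}.$$
The symbol of $D$ is $iZ^\lambda$. Factoring $g$ in $\tau$ gives
$$|g(Z^\lambda)|\gtrsim|g(Z)|+\lambda|Z|+\lambda^2,\qquad\big|\mathcal E^k[g(Z^\lambda)^{-1}]\big|\lesssim|g(Z^\lambda)|^{-1}.\tag{15}$$
For $L\le2T$, split $e^{-\lambda t}\phi_L=u_L+\tilde u_L$, where
$$\hat u_L(Z)=-\psi\big(g(Z)/h\big)\,\frac{\widehat{F_L}(Z^\lambda)}{g(Z^\lambda)}.$$

**The part near the cone.** Estimate (14) holds on the support of $\hat u_L$. So for $1\le|\alpha|\le2$,
$$\big|\mathcal E^{\le3}\widehat{D^\alpha u_L}\big|\lesssim AL^{-\beta+\delta}\mu,\qquad\mu(Z)=\frac{|Z|^{-1/4}\langle Z\rangle^{-9}}{|g(Z)|+\lambda|Z|}.\tag{16}$$
For $W\in\mathcal S$ we have $\mu(rW)\approx r^{-9/4}\langle r\rangle^{-9}/(|g(W)|+\lambda/r)$. By Lemma 2, the shell $|Z|\approx r$ contributes $O(r^{1/4}\langle r\rangle^{-9}\ell(\lambda/r)^2)$ to $[\mu]_\zeta$. Hence, for $R\ge2$,
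$$[\mu]_\zeta\lesssim\log^2T,\qquad\big[\mu\,\mathbf 1_{|Z|\notin(4/R,\,R/2)}\big]_\zeta\lesssim R^{-1/4}\log^2T.\tag{17}$$

**The part away from the cone.** The function $\tilde u_L$ is obtained from $e^{-\lambda t}F_L$ by the multiplier $\sigma=-(1-\psi(g/h))/g(Z^\lambda)$. It satisfies $|\partial^\alpha\sigma|\lesssim h^{-1-|\alpha|}\langle Z\rangle^{|\alpha|}$. Commuting with $S$ produces the multiplier $-\mathcal E\sigma$.

Both $\langle Z\rangle^{-10}\sigma$ and $\langle Z\rangle^{-10}\mathcal E\sigma$ have $H^5(\mathbb R^4)$ norm $O(h^{-7})$. Their kernels, multiplied by $\langle X\rangle^2$, therefore have $L^1$ norm $O(h^{-7})$. Weighted Young's inequality and (11) give
$$\|\langle t\rangle^2\Gamma^{\le1}D\tilde u_L\|_{L^\infty}\lesssim\varepsilon h^{-7}L^\delta,\qquad\|\langle t\rangle\partial^{\le3}\tilde u_L\|_{L^2}\lesssim\varepsilon h^{-7}L^{1/2+\delta}.$$
Fix $\tilde\chi\in C_c^\infty(\frac14,4)$ equal to one on $[\frac12,2]$. Using (3), we conclude that for $|\alpha|\le2$,
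$$|\Gamma^{\le1}D\tilde u_L|\lesssim\varepsilon T^{-3/2}\ \ (t\approx T),\qquad\sum_{L\le2T}\|\tilde\chi(t/T)D^\alpha\tilde u_L\|_\zeta\lesssim\varepsilon T^{-1/3}.\tag{18}$$

**Lemma 6.** $|\Gamma^{\le1}\partial\phi|\lesssim A\langle t\rangle^{-1}$.

*Proof.* We integrate by parts radially, as in [KW]. The identity $(1+\mathcal E-\mathcal E^2)e^{iX\cdot Z}=\langle X\cdot Z\rangle^2e^{iX\cdot Z}$ gives
$$\Big|\int e^{iX\cdot Z}\mathfrak a\,dZ\Big|\lesssim\int\langle X\cdot Z\rangle^{-2}|\mathcal E^{\le2}\mathfrak a|\,dZ.\tag{19}$$
The same holds for integrals over $\Sigma$ with measure $d\xi$. Applying $S$ costs one more $\mathcal E$.

Take $g=\tau^2-|\xi|^2$ and $T\le t\le2T$. If $L\le T/2$, then $\phi_L$ coincides at time $t$ with the free wave
$$\phi_L^+=\sum_\pm\frac{\pm1}{(2\pi)^3}\int e^{i(x\cdot\xi\pm t|\xi|)}\,\frac{\widehat{F_L}(\pm|\xi|,\xi)}{2i|\xi|}\,d\xi.\tag{20}$$
By (14) with $\lambda=0$, (19) and Lemma 1,
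$$|\Gamma^{\le1}\partial\phi_L^+|\lesssim AL^{-\beta+\delta}\int_0^\infty r^{-5/4}\langle r\rangle^{-9}(r|X|)^{-1}r^2\,dr\lesssim AL^{-\beta+\delta}t^{-1}.$$
This is summable in $L$.

For $L\in\{T,2T\}$, write $\partial\phi_L=e^{\lambda t}D(u_L+\tilde u_L)$. Lemma 1 gives
$$\int\langle X\cdot Z\rangle^{-2}\mu\,dZ\lesssim\sum_{r\in2^{\mathbb Z}}r^{7/4}\langle r\rangle^{-9}\frac{\ell(\lambda/r)}{r|X|}\lesssim\frac{\log T}t.$$
By (16) and (19), $u_L$ contributes $O(AT^{-\beta+\delta}t^{-1}\log T)$. The contribution of $\tilde u_L$ is bounded by (18). Now use (9), and local theory for $t\le2$. ∎

It remains to improve (B2), since Lemma 6 with $A=C\varepsilon$ then improves (B1).

## 6. Proof of Proposition 4

Fix $a$, a dyadic $T$, $\lambda'\ge0$, and $Z\ne0$ with $|g_a(Z)|\le4T^{-\kappa}$. Put $f=e^{-\lambda't}F_T^a$ and $\zeta=Z/|Z|$. Call a quantity *acceptable* if it is $O(\varepsilon T^{-\beta}|Z|^{-5/4})$. We must show that $\hat f(Z)$ is acceptable.

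By (12), we may assume that $T$ exceeds a large constant and that $|Z|\le T^\delta$. We may also assume $T\le4T_*$, since otherwise $f=0$. Then $f=\eta F^a$ with $\eta=e^{-\lambda't}\chi_T\theta$ for $t>0$. The rescaled cutoffs $\eta(T\,\cdot)$ are supported in $[\frac12,2]$ and have uniformly bounded derivatives of each order. We use §5 with $A=\varepsilon_1$, $\lambda=1/T$ and $h=T^{-\kappa}$.

**Step 1: average along the ray.** Choose $K\in C_c^\infty(-\frac12,\frac12)$ with integral one and vanishing moments of orders $1,\dots,n-1$. Define
$$\Lambda f=\int K(s)\hat f\big((1+T^{-\delta}s)Z\big)\,ds=\int f(X)e^{-iX\cdot Z}\hat K(T^{-\delta}X\cdot Z)\,dX.\tag{21}$$
By Taylor's formula and (12), $\hat f(Z)-\Lambda f=O(\varepsilon T^{2-n\delta})$, which is acceptable. By (2),
$$|\Lambda(f_1f_2)|\lesssim T^\delta|Z|^{-1}\|f_1\|_\zeta\|f_2\|_\zeta.\tag{22}$$
In particular, $\Lambda(f_1f_2)$ is acceptable whenever
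$$\|f_1\|_\zeta\|f_2\|_\zeta\lesssim\varepsilon T^{-1.1\beta}.\tag{23}$$
By (3), smooth time cutoffs at scale $T$ do not affect these estimates.

**Step 2: reduce to the parts near the cones.** Put $u^b=\sum_{L\le2T}u_L^b$, and define $\tilde u^b$ likewise. On the support of $\eta$,
$$\partial^\alpha\phi^b=e^{\lambda t}\tilde\chi(t/T)D^\alpha(u^b+\tilde u^b).$$
For $1\le|\alpha|\le2$, the right side has $\|\cdot\|_\zeta$ norm $O(\varepsilon_1\log^2T)$, by (16)–(18).

The cubic remainder of $F^a$ is a sum of products $\partial\phi\cdot\mathcal R$, where $\mathcal R$ is smooth and vanishes to second order in $(\partial\phi,\partial^2\phi)$. By (B1) and (10), $\|\eta\mathcal R\|_{H^1(\mathbb R^4)}\lesssim\varepsilon T^{-1/2+\delta}$. So these terms satisfy (23). By (18), so do the quadratic terms containing a factor $\tilde u$.

We are left with the terms $\Lambda(\eta_1B(u^b,u^c))$. Here $\eta_1=e^{2\lambda t}\eta$, and $B$ has symbol $m_{abc}(Z_1^\lambda,Z_2^\lambda)$. Thus $B(f_1,f_2)$ is a combination of products $D^\alpha f_1D^{\alpha'}f_2$ with $1\le|\alpha|,|\alpha'|\le2$. By (22),
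$$|\Lambda(\eta_1B(u^b,u^c))|\lesssim\varepsilon^{3/2}T^{2\delta}|Z|^{-1}.\tag{24}$$
If $T_*\le\varepsilon^{-1/(4\beta)}$, then $\varepsilon^{1/2}\lesssim T^{-2\beta}$ and (24) is acceptable. This proves the proposition in that case. Assume from now on that the null condition holds.

**Step 3: remove extreme frequencies and late sources.** If $|Z|\le T^{-8\beta}$, then (24) is acceptable. So, with $R=2T^{8\beta}$, we may assume $R^{-1}\le|Z|\le R$.

Apply to both inputs the multiplier $\psi(2|W|/R)-\psi(R|W|/2)$, where $W$ is the input frequency. By (17), the errors satisfy (23).

Call $L$ *early* if $L\le T^{3/4}$, and *late* otherwise. By (16) and (17), the interaction of the two late parts has
$$\|f_1\|_\zeta\|f_2\|_\zeta\lesssim\varepsilon_1^2T^{-\frac32(\beta-\delta)}\log^4T,$$
so it also satisfies (23).

Since $m_{abc}(Z_1,Z_2)=m_{acb}(Z_2,Z_1)$, it remains to estimate $\Lambda(\eta_1B(f_1,f_2))$ in the following situation. The function $f_1$ is a frequency-localized sum of some of the $u_L^b$, and $f_2$ is the frequency-localized sum of the early $u_L^c$. By (14) and (15), in the notation of Lemma 3,
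$$|\hat f_1|\lesssim\varepsilon_1R^3\nu_b\mathbf 1_{|g_b|\le2h},\qquad|\hat f_2|\lesssim\varepsilon_1R^3\nu_c\mathbf 1_{|g_c|\le2h}.\tag{25}$$

**Step 4: the early wave must travel along $Z^\perp$.** Split $f_2=f_2'+f_2''$, where
$$\widehat{f_2'}(W)=\psi\big(g_c(W,Z)/h\big)\hat f_2(W).$$
We claim that, for every $j$ and $|\alpha|\le2$,
$$|D^\alpha f_2''(X)|\lesssim_j\varepsilon T^{-j}\quad\text{if }T/2\le t\le2T\text{ and }|X\cdot Z|\le T^{1/2}.\tag{26}$$

In the Fourier inversion integral, integrate by parts with the divergence-free vector field
$$V=g_c(W,\mathbf e)\,Z\cdot\partial_W-g_c(W,Z)\,\mathbf e\cdot\partial_W.$$
On the support of $\widehat{f_2''}$ we have $|g_c(W,Z)|\ge h$. Hence
$$\Phi:=V(X\cdot W)=g_c(W,\mathbf e)\,X\cdot Z-g_c(W,Z)\,t$$
satisfies $|\Phi|\gtrsim hT$. Each application of $V$ to the amplitude or to $1/\Phi$ costs $O(R^2T^{3/4})$, for the following reasons.

* The field $V$ is linear, with matrix of size $O(R)$, and $|W|\le R$.
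* The early sources are supported in $|X|\lesssim T^{3/4}$. So the $k$th derivatives of their transforms are $O_k(\varepsilon T^{2+3k/4})$.
* Each derivative of a cutoff costs $O(R/h)$, and $R/h\le T^{3/4}$.
* We have $Vg_c(W)=0$, so $V^kg_c(W^\lambda)=O(\lambda R^{k+1})$ for $k\ge1$. Meanwhile $|g_c(W^\lambda)|\gtrsim\lambda/R$.
* We have $V^k\Phi=O(R^{k+2}T)$.

Each integration by parts therefore gains $R^2T^{3/4}/(hT)\lesssim T^{-1/5}$. This proves (26).

The transforms of $D^\alpha f_1$ and $D^\alpha f_2''$ are supported in $|W|\le R$, and their derivatives of order at most five are $O(\varepsilon T^C)$. So both functions have $L^1\cap L^\infty$ norm $O(\varepsilon T^C)$. Where $|X\cdot Z|>T^{1/2}$, the factor $\hat K$ in (21) is $O_j(T^{-j})$ for every $j$. Together with (26), this shows that $\Lambda(\eta_1B(f_1,f_2''))$ is acceptable.

**Step 5: the resonant term.** Multiplication by $\eta_1$ is convolution with $\hat\eta_1$ in the time frequency, and
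$$\|\hat\eta_1\|_{L^1}\lesssim1,\qquad\int_{|\tau'|>h}|\hat\eta_1(\tau')|\,d\tau'\lesssim T^{-1}.$$
Also $m_{abc}(Z_1^\lambda,Z_2^\lambda)=m_{abc}(Z_1,Z_2)+O(\lambda R^2)$.

Let $\mathcal M_{\tau'}$ and $\mathcal D$ be the measure and set of Lemma 3, with $Y=-\tau'\mathbf e$ and with $4h$ in place of $h$. Its size hypotheses hold because $T$ is large. By (21), (25) and Lemma 3,
$$\begin{aligned}|\Lambda(\eta_1B(f_1,f_2'))|&\lesssim\varepsilon_1^2T^\delta R^6\int|\hat\eta_1(\tau')|\int_{\mathcal D}\big(|m_{abc}|+\lambda R^2\big)\,d\mathcal M_{\tau'}\,d\tau'\\&\lesssim\varepsilon_1^2T^\delta R^{C_1+9}\big(T^{-\kappa c_1}+T^{-1}\big).\end{aligned}$$
For $|\tau'|>h$ we used only the mass bound.

The constants $C_1,c_1$ do not depend on $\beta$. Choose $\beta$ so that
$$(8C_1+75)\beta\le\min(\kappa c_1,1).$$
The last bound is then $O(\varepsilon T^{-2\beta})$, which is acceptable. This proves Proposition 4. ∎

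## 7. Proof of the theorems

For Theorem A, take $\beta$ as in Step 5 and $J=[4,\infty)$. For Theorem B, take $\beta=\min(10^{-3},1/(4M))$ and $J=[4,\varepsilon^{-M}]$.

Consider the set of $T_*\in J$ for which the truncated solution exists on $[0,2T_*]$ and satisfies (B1) and (B2). For small $\varepsilon$, it has three properties.

* It contains $4$, by local theory.
* It is closed. Indeed, (B1) bounds all Sobolev norms on bounded time intervals, so we can pass to limits in $T_*$.
* It is open in $J$, by Proposition 4 and continuous dependence on $T_*$. Here (B2) involves only finitely many $L$, and its best constant is continuous in the $C_c^\infty$ topology of the sources.

Hence this set is all of $J$. The truncated solution solves (1) for $t\le T_*$, so local uniqueness gives the existence, uniqueness and decay statements of both theorems.

For scattering, take $T_*$ arbitrarily large. The estimates of §5 then hold for the global solution with $A=C\varepsilon$. By (14), (20) and Plancherel,
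$$\|\partial\phi_L^+(t)\|_{L^2}\lesssim\varepsilon L^{-\beta+\delta}.$$
So $\phi_+=\sum_L\phi_L^+$ converges in the energy space. For $T\le t\le2T$, (9) gives
$$\phi-\phi_+=\phi_T+\phi_{2T}-\sum_{L\ge T}\phi_L^+.$$
By (3) and (16)–(18) with $\zeta=\mathbf e$, the first two terms have energy norm $O(\varepsilon T^{-\beta+\delta}\log^2T)$. Hence $\|\partial(\phi-\phi_+)(t)\|_{L^2}\lesssim\varepsilon\langle t\rangle^{-\beta/2}$. ∎
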